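\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}

\newcommand{\bc}{{\mathbb C}}
\newcommand{\br}{{\mathbb R}}
\newcommand{\bz}{{\mathbb Z}}
\newcommand{\bq}{{\mathbb Q}}
\newcommand{\bt}{{\mathbb T}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newenvironment{pf}{\begin{trivlist}\item[]{\bf Proof:\ }}
{\mbox{}\hfill\rule{.08in}{.08in}\end{trivlist}}

\begin{document}
\title[Exotic conformal structures]
{Exotic conformal structures on finite covers of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every closed hyperbolic 3-manifold has a finite cover whose fundamental group is a Zariski dense convex cocompact subgroup of $SO(4,1)$. These representations cannot be deformed to the Fuchsian one. No totally geodesic surface is needed.
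\end{abstract}

\section{Introduction}

\subsection{3-dimensional lattices in $SO(4,1)$}

Let $M$ be a closed hyperbolic 3-manifold. The inclusion of $SO(3,1)$ in $SO(4,1)$ gives the {\em Fuchsian} action of $\pi_1(M)$ on $H^4$. Are there other discrete faithful actions?

If $M$ contains an embedded totally geodesic surface, one can bend along it, see D. Johnson and J. Millson, \cite{JM}. Variants use branched totally geodesic surfaces, \cite{BS,Mo}, and some sporadic flexible manifolds are known, see \cite{CLT,Mo}. In the other direction, M. Kapovich, \cite{Ka}, K. Scannell, \cite{Sc}, and S. Francaviglia and J. Porti, \cite{FP}, proved local rigidity for infinite families of Dehn fillings. The general picture is poorly understood, see \cite{Ka2,KS}. To our knowledge, all existing constructions depend on a special feature of $M$, and it was not known whether non-Fuchsian actions occur in every commensurability class. We show that they do.

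\begin{thm}\label{main}
Let $M$ be a closed hyperbolic 3-manifold. There exist a finite cover $M'$ and a faithful convex cocompact representation $\rho:\pi_1(M')\to SO(4,1)^0$ such that
\begin{enumerate}
\item the image of $\rho$ is Zariski dense, and its quotient of $H^4$ is diffeomorphic to $M'\times\br$;
\item $\rho$ and the Fuchsian representation lie in different components of $Hom(\pi_1(M'),SO(5,\bc))$.
\end{enumerate}
Given $\varepsilon>0$, one can also require a $\rho$-equivariant $(1+\varepsilon)$-bi-Lipschitz embedding $H^3\to H^4$.
\end{thm}

\subsection{Flat conformal structures}

Nonstandard uniformizable conformal structures were built on particular hyperbolic 3-manifolds by B. Apanasov, \cite{Ap}. Taking a boundary component of $M'\times\br$, we get the following general statement.

\begin{co}
Every closed hyperbolic 3-manifold has a finite cover carrying a uniformizable flat conformal structure with faithful, Zariski dense holonomy, which cannot be deformed to the hyperbolic structure. In particular, the deformation space of flat conformal structures on this cover is disconnected.
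\end{co}

Our representations arise like the periodic orbits that G. Birkhoff and D. Lewis, \cite{BL}, found near an elliptic fixed point. One needs a unitary character $\chi$ with $H^1(M,\br^{3,1}\otimes\chi)\neq0$, and a quartic coefficient, the twist, which does not vanish. The character is produced by eta invariants. The twist is made nonzero by choosing the cover suitably.

\textbf{Question}. Does the conclusion of Theorem \ref{main} already hold in a cover whose degree is bounded by an explicit function of the volume of $M$?

\subsection{Plan of the paper}

Section \ref{crit} gives a cohomological criterion for the existence of $\rho$. Section \ref{eta} produces unitary characters with nonzero cohomology. Section \ref{flow} uses the suspension flow of a fibration to compute the linking of distant cycles. This serves in section \ref{chamber} to build covers with generic behaviour, whose twist is studied in section \ref{sheet}. Theorem \ref{main} is proved in section \ref{end}.

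\section{A bifurcation criterion}\label{crit}

\subsection{Preliminaries}

All manifolds are oriented, and $M=\Gamma\backslash H^3$. Write $\mathfrak{so}(4,1)=\fh\oplus V$, where $\fh=\mathfrak{so}(3,1)$ and $V=\br^{3,1}$. Then $[V,V]=\fh$, and $\fh\otimes\bc=\fh^+\oplus\fh^-$ is the sum of two inequivalent irreducible $\Gamma$-modules. The Killing form $\la\ ,\ \ra$ is extended complex bilinearly and combined with the wedge product. Each point of $H^3$ determines a Cartan involution, hence a positive metric on the coefficients. Let $\star$ be the Hodge star composed with this involution.

Put $T(M)=H^1(M,\bz)\otimes\bc^*$, and let $t^a$ be the character attached to $t\in\bc^*$ and an integral class $a$. The compact part of a torus $T$ is denoted by $T^1$. For a character $\chi$, write $V_\chi=V\otimes\chi$ and $\fh_\chi=\fh\otimes\chi$. Let
$$Z=Z(M)=\{\chi\in T(M):H^*(M,V_\chi)\neq0\}.$$
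This is an algebraic set, defined over a number field and invariant under inversion. Here $H^0=H^3=0$ and $\dim H^1=\dim H^2$. We shall use the following facts.
\begin{itemize}
\item If $\chi$ is unitary, $\fh_\chi$ is acyclic. This is the vanishing theorem of Weil and Matsushima--Murakami, \cite{MM}, whose Bochner argument is unaffected by a unitary twist.
\item If $u$ is a fibered class, the $t$ such that $\chi t^u\in Z$ are eigenvalues of the monodromy on twisted cohomology of the fibre. They are finite in number and locally bounded in $\chi$.
\item $\Gamma$ is virtually special, and its quasi-convex subgroups are separable virtual retracts, \cite{Ag2,HW}.
\end{itemize}

\subsection{The twist}

Suppose that $\dim H^1(M,V_\chi)=1$ and that $\fh_{\chi^2}$ is acyclic. Let the closed forms $\psi_\pm$ generate $H^1(M,V_{\chi^{\pm1}})$. The {\em twist} is
\begin{equation}\label{twist}
\tau=\int_M\la[\psi_-,\psi_-],d^{-1}[\psi_+,\psi_+]\ra
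+2\int_M\la[\psi_+,\psi_-],d^{-1}[\psi_+,\psi_-]\ra .
\end{equation}
It is the obstruction to completing $s_+\psi_++s_-\psi_-$ to a flat connection over $\bc[s_+,s_-]/(s_+^3,s_-^2)$, where $\Gamma$ acts on $s_\pm$ by $\chi^{\pm1}$. So $\tau=0$ means that a cocycle lifts to a certain unipotent group. This condition does not depend on choices, and is constructible in $\chi$.

We call $\chi$ {\em nondegenerate} if $\tau$ is defined and nonzero. We call it {\em transverse} to $a\in H^1(M,\bz)$ if $a\cup\psi_+\neq0$ in $H^2(M,V_\chi)$.

\subsection{The criterion}

Let $m\geq8$ be even and $A=\bz/m\times S^1$. Call $(j,x)\in A$ odd or even according to $j$.

\begin{Prop}\label{criterion}
Let $A\to T(M)^1$ be a homomorphism which restricts to $x\mapsto x^a$ on $S^1$. Let $\cR$ be the set of odd elements mapped into $Z$. Assume that
\begin{enumerate}
\item $\cR$ is finite, and its elements are nondegenerate and transverse to $a$;
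\item there are $\chi_*\in\cR$ of infinite order and a possibly discontinuous character $\epsilon_0:A\to S^1$ with $\cR\cap\ker\epsilon_0=\{\chi_*^{\pm1}\}$.
\end{enumerate}
Then Theorem \ref{main} holds for $M$.
\end{Prop}

\begin{pf}
Fix a small real $\mu\neq0$. By Kronecker's theorem, there are continuous characters $\epsilon(j,x)=e^{2\pi irj/m}x^q$ with $q\to+\infty$ and $\epsilon(\chi_*)\to e^{-i\mu}$, which stay away from $1$ on $\cR\setminus\{\chi_*^{\pm1}\}$, uniformly in $\mu$. The finite group $C=\ker\epsilon$ contains $\chi=\chi_*e^{i\delta}$, where $q\delta\to\mu$. All odd elements of $C$ other than $\chi^{\pm1}$ are at distance at least $c_0/q$ from $\cR$. Constants are independent of $q$ and $\mu$.

Let $M_C$ be the abelian cover dual to $C$. Forms on $M_C$ split as $\omega=\sum_{\kappa\in C}\omega_\kappa$. The sum of the Sobolev $H^4$ norms of the $\omega_\kappa$ is an algebra norm which controls the $C^2$ norm, with uniform constants. We consider real coclosed 1-forms $\omega=\psi+b$, where $\psi$ is $V$-valued with only odd components and $b$ is $\fh$-valued with only even components. We look for a critical point of
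$$\mathcal S(\omega)=\frac1{|C|}\int_{M_C}\tfrac12\la\omega,d\omega\ra+\tfrac16\la\omega,[\omega,\omega]\ra .$$
At such a point the curvature $F$ is coexact. Since $H^3$ vanishes over the compact group $A$, we have $\|F\|\leq c\|dF\|$. Bianchi's identity $dF=-[\omega,F]$ then gives $F=0$, provided $\omega$ is small.

The operator $D=\star d$ is self-adjoint on coclosed 1-forms, and it is uniformly invertible on the $\fh$ part. By transversality, near each point of $\cR$ exactly one eigenvalue of $D$ vanishes, and it does so to first order. Let $\lambda\sim\lambda'\delta$ be this eigenvalue at $\chi$, and let $\psi_\chi$ be a unit eigenform. On the orthogonal complement of $\psi_\chi$ and $\bar\psi_\chi$, the inverse of $D$ has norm $O(q)$. Compute the real number $\tau=\tau(\chi_*)$ with a unit harmonic $\psi_+$ and $\psi_-=\bar\psi_+$, and choose the sign of $\mu$ so that $\lambda\tau>0$.

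The equation for $b$ has a unique small solution. Its leading term is $-\frac12d^{-1}\Pi[\psi,\psi]$, where $\Pi$ projects onto closed forms. What remains is an analytic equation $D\psi=O(\|\psi\|^3)$. Write $\psi=\zeta\psi_\chi+\bar\zeta\bar\psi_\chi+\psi'$, with $|\zeta|^2\leq4\lambda/\tau$. Since $q|\zeta|^2=O(\mu)$, the contraction principle solves for $\psi'=O(q|\zeta|^3)$. The reduced functional is
$$\mathcal S=\lambda|\zeta|^2-\tfrac14\tau|\zeta|^4+O(q|\zeta|^6+|\delta||\zeta|^4),$$
and the error is $O(\mu\lambda^2)$. The main term vanishes on the boundary of the disc, and it equals $\lambda^2/\tau$ when $|\zeta|^2=2\lambda/\tau$. For small $\mu$, there is therefore an interior extremum with $\mathcal S\neq0$.

We get a flat connection $d+\omega$ with $\|\omega\|=O(q^{-1/2})$. Its Chern--Simons density is a multiple of $\la\omega,[\omega,\omega]\ra=O(q^{-2})$. So on some component $M'$ of $M_C$, its Chern--Simons integral is nonzero and is $O(1/q)$. Modulo a fixed discrete group of periods, this integral is constant on the components of $Hom(\pi_1(M'),SO(5,\bc))$. This proves statement (2) of the theorem for the holonomy $\rho$, when $q$ is large.

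The tautological timelike section develops to a $\rho$-equivariant map $H^3\to H^4$, which is $C^2$ close to an isometric embedding on every unit ball. Such a map is a $(1+\varepsilon)$-bi-Lipschitz embedding, and its normal exponential map is a diffeomorphism, see \cite{Ep}. Hence $\rho$ is faithful and convex cocompact, with quotient $M'\times\br$. If it were not Zariski dense, it would preserve a copy of $H^3$. It would then be Fuchsian by Mostow rigidity, contradicting (2).
\end{pf}

\section{Unitary characters with nonzero cohomology}\label{eta}

\subsection{Eta invariants}

For unitary $\chi$, let $B$ be the odd signature operator with coefficients in $V_\chi$, defined with $\star$ as in G. Lusztig's treatment of indefinite flat bundles, \cite{Lu}. Let $\eta(M,\chi)$ be its eta invariant, \cite{APS}. It is a bounded even function on $T(M)^1$. Away from $Z$ its derivative is given by a local formula, so it is independent of $\chi$, and hence zero. Thus $\eta$ is locally constant off $Z$. For an abelian cover $M'$ we have $\eta(M',\chi)=\sum_\zeta\eta(M,\chi\zeta)$, summed over the characters of the deck group.

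The next lemma follows an argument of J. Cheeger and M. Gromov, \cite{CG}.

\begin{lemma}\label{limit}
If the injectivity radii of finite covers $M_i$ tend to infinity, then $\eta(M_i,\chi)/\mathrm{vol}(M_i)\to0$.
\end{lemma}

\begin{pf}
We have $\sqrt\pi\,\eta=\int_0^\infty t^{-1/2}\mathrm{Tr}(Be^{-tB^2})dt$. On $H^3$ the pointwise trace of $Be^{-tB^2}$ vanishes, since reflections change the sign of $B$. By Gaussian estimates, the integral over $[0,t_0]$ is $o(\mathrm{vol}(M_i))$. The rest is at most $\sqrt\pi\,\mathrm{Tr}(e^{-t_0B^2})$. After division by the volume, this converges to the corresponding density on $H^3$. That density tends to $0$ as $t_0\to\infty$, because $H^3$ carries no $L^2$ harmonic $V$-valued forms, \cite{Bo}.
\end{pf}

\begin{lemma}\label{nonzero}
$M$ has a finite cover $M_0$, with a triple cover $M_0'$, such that $\eta(M_0',\chi)\neq3\eta(M_0,\chi)$ for all $\chi\in T(M_0)^1$.
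\end{lemma}

\begin{pf}
By H. Sun's theorem, \cite{Su}, some finite cover $M_0$ maps with degree $2$ to the lens space $L(3,1)$. Let $M_0'$ be the induced triple cover. Modulo $\bz$, the difference $\eta(M'_0)-3\eta(M_0)$ is unchanged along paths of self-adjoint operators on $M_0$ with a given elliptic symbol, because variations are local. The symbol of $B$ is that of three copies of the untwisted signature operator and one copy of its negative. So our difference is congruent to twice the untwisted one. The latter is, modulo $\bz$, an invariant of bordism over $B(\bz/3)$. It equals $\pm2/3$ for $L(3,1)$, whose eta invariant is $\mp2/9$, \cite{APS}. Our difference is thus congruent to $\pm8/3$.
\end{pf}

\subsection{Rich surfaces}

Let $R\subset M$ be an embedded surface with quasi-Fuchsian components. For a finite cover $M'$, let $H_R(M')\subset H^1(M',\br)$ be spanned by the components of the preimage of $R$. Say that $R$ is {\em rich} if, for every $M'$, every nonzero linear form on $H_R(M')$ takes both signs on the intersection of $H_R(M')$ with some closed fibered cone. Preimages of rich surfaces are rich.

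\begin{lemma}\label{rich}
Let $F\subset M$ be a connected embedded quasi-Fuchsian surface. In some finite cover, a component of its preimage is a component of a rich surface.
\end{lemma}

\begin{pf}
After passing to a cover, $\Gamma$ retracts onto the free product of $\pi_1(F)$ and a free group of rank $2$. Then $F$ minimizes the Thurston norm, since every homologous surface maps onto it with degree one. There is also a class $w$, vanishing on $\pi_1(F)$, such that $([F],w):\Gamma\to\bz^2$ is onto. In the associated $(\bz/2n)^2$-cover $M_n$, the lifts of $F$ are indexed by $(\bz/2n)^2$. Let $R_0$ and $R_1$ be the unions of the lifts with first index $0$ and $n$. They are homologous. Their union $R$ is norm minimizing, by D. Gabai's theorem that this property passes to covers, \cite{Ga}.

We claim that for large $n$, $F_0\cup-F_1$ is norm minimizing for all components $F_i\subset R_i$. A minimizing representative $F'$ has a bounded number of incompressible components, of bounded genus. Homotope them to pleated surfaces, so that they have bounded diameter. The $M_n$ are uniformly quasi-isometric to flat tori of side $2n$. So there is a wide annular region which separates $F_0$ from $F_1$ and misses $F'$. It splits the null-homologous cycle $F'-F_0+F_1$ into an inner and an outer part. Using paths in the annular region, every loop can be written as a sum of loops, each missing one of the two parts. Hence both parts have zero intersection with every loop. So $F'$ splits into surfaces homologous to $F_0$ and to $-F_1$, which proves the claim.

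By \cite[Theorem 5.1]{Ag1}, in a further cover each of the classes $[R]$ and $[F_0]-[F_1]$ lies in a closed fibered cone. This persists in all deeper covers. Moreover, a closed fibered cone containing the class of a norm minimizing surface contains the classes of its components.

Now suppose that a linear form $h\neq0$ on some $H_R(M')$ never takes both signs on such a cone. Then it is, say, nonnegative on all components over $R$, and positive on one of them. Since $R_0$ and $R_1$ are homologous, $h$ is positive on the preimages of some $F_0$ and of some $F_1$. But $[F_0]$ and $-[F_1]$ lie in a common cone, a contradiction.
\end{pf}

Let $T_R\subset T(M)$ be the subtorus generated by the classes of the components of $R$.

\begin{Prop}\label{jump}
After passing to a finite cover, $M$ fibers and contains a rich surface $R$ with the following property. For an open set of $\chi\in T(M)^1$, the function $\eta$ takes two different values on $\chi T_R^1\setminus Z$.
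\end{Prop}

\begin{pf}
By \cite{KM,BW}, $\Gamma$ acts properly and cocompactly on the cube complex dual to finitely many quasi-Fuchsian surfaces, which we call walls. By \cite{Ag1,Ag2,HW}, we may assume that $M$ fibers, that the walls are embedded, and that $\Gamma$ embeds in the right-angled Coxeter group generated by the hyperplanes. Pass to a regular cover dominating those given by Lemma \ref{rich}. Now every component of the preimage of a wall is a component of a rich surface.

Apply Lemma \ref{nonzero}. Let $u$ be a fibered class, and choose $t\in S^1$ so that $\chi=t^u$ avoids $Z$ in all finite covers. After renaming, $\eta(M_0,\chi)\neq0$. Let $M_{i+1}$ be the smallest cover of $M_i$ which kills the mod $2$ classes of all components of preimages of walls. These covers are regular over $M_0$. They dominate the tower obtained by repeated doubling along faces in the proof of \cite[Theorem 2.2]{Ag1}, so their injectivity radii tend to infinity.

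By Lemma \ref{limit}, $\eta$ is not multiplicative along this tower. Refine the tower into double covers. Each step is given by a character $(-1)^a$, where $a$ is a sum of components of one rich surface $R$. At some step $\eta(\chi)\neq\eta(\chi(-1)^a)$, and this is an open condition on $\chi$.
\end{pf}

\subsection{A long cyclic cover}

From now on, $M$ and $R$ are as in Proposition \ref{jump}. A fibered class is nonzero on every component $F$ of $R$. So $V_\chi$, $\fh_{\chi^2}$ and their duals have no invariants on $F$ when $\chi$ is Zariski generic. We only use such $\chi$. Characters in $T_R$ will be regarded as trivialized along $R$.

\begin{Prop}\label{chain}
There exist a finite cover $\hat M$, a union $S_0\subset\hat M$ of homeomorphic lifts of components of $R$, an integral class $v\in H_R(M)$ and $z_0\in S^1$ with the following properties. Let $W$ be $\hat M$ cut along $S_0$, and let $k_0=\dim H^1(S_0,V_\chi)$.
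\begin{enumerate}
\item For an open set of unitary $\chi$, $|\eta(\hat M,\chi z_0^v)-\eta(\hat M,\chi)|>2k_0$.
\item For $\chi$ in a nonempty Zariski open set $U$ and all $z\in\bc^*$, the space $H^1(W,V_{\chi z^v})$ injects into $H^1(\partial W,V_\chi)$. Its image $\Lambda(\chi,z)$ has dimension $k_0$ and is not constant in $z$.
\end{enumerate}
\end{Prop}

\begin{pf}
For a nonzero character $h$ of $T_R$, let $T_h$ be the identity component of its kernel, and put $Z_h=\{\chi:\chi T_h\subset Z\}$. We first show that $Z_h$ does not dominate $T(M)/T_R$.

Otherwise $Z$ contains an irreducible hypersurface $\{\Phi=0\}$ which is invariant under $T_h$ but not under $T_R$. On $H_R(M)$, the width of the Newton polytope of $\Phi$ is then a positive multiple of $|h|$. For a fibered class $u$, the initial forms of $\Phi$ in the directions $\pm u$ are monomials. Indeed, a zero of an initial form would give zeros $\chi_it_i^{\pm u}$ of $\Phi$, with $\chi_i$ convergent and $t_i\to\infty$. Hence the width is linear on each closed fibered cone. This contradicts richness.

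Choose $\chi$ as in Proposition \ref{jump}, outside the closures of all the sets $Z_hT_R$. On $\chi T_R^1$, the function $\eta$ has a nonzero Fourier coefficient at some $h\neq0$. The torus $T_h$ is nontrivial, since otherwise this coset would miss $Z$. Take a primitive cocharacter $w$ of $T_h$ which is generic with respect to the exponents of a set of equations of $Z$. Then every orbit of $t\mapsto t^w$ contained in $Z$ lies in $Z_h$.

The average $\bar\eta$ of $\eta$ over the circles $e^{i\theta w}$ has the same Fourier coefficient at $h$. So $\bar\eta(\chi_1)\neq\bar\eta(\chi_2)$ for two points of our coset, none of whose torsion translates lie in $Z$. Let $\hat M$ be the cyclic cover of degree $l$ defined by $w$. Then $\eta(\hat M,\chi_i)/l\to\bar\eta(\chi_i)$. The class $w$ comes from the dual graph of $R$. So it vanishes on the complement in $\hat M$ of a union $S_0$ of lifts, whose number is bounded independently of $l$. Take $l$ large, and perturb $\chi_2$ to the form $\chi_1z_0^v$. This gives (1).

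Let $U$ consist of the generic $\chi$ such that $\chi^{\pm1}$ avoids the closure of $Z_hT_R$, and put $\chi'=(\chi z^v)^{\pm1}$. The space $H^1(W,\partial W;V_{\chi'})$ injects into $H^1(\hat M,V_{\chi't^w})$ for every $t$. If it were nonzero, the whole orbit $\chi't^w$ would lie in $Z$, which is excluded. Injectivity follows, and duality gives $H^2(W,V_{\chi'})=0$. The Euler characteristic then gives the dimension. Finally, $H^1(\hat M,V_{\chi z^v})$ is the intersection of $\Lambda(\chi,z)$ with the diagonal. By (1), $\Lambda$ is nonconstant in $z$, after shrinking $U$.
\end{pf}

\section{Cohomology along the suspension flow}\label{flow}

\subsection{A chain contraction}

Fix a fibration of $M$ with class $u$. Its pseudo-Anosov suspension flow $\varphi$ may be assumed smooth, \cite{GK}. We use the singular solvable metric of J. Cannon and W. Thurston, \cite{CT}. The universal cover is $\cO\times\br$, where $\cO$ is the universal cover of the fibre with its singular flat structure, and the metric is $e^{2s}dt_1^2+e^{-2s}dt_2^2+ds^2$. It is quasi-isometric to $H^3$. The flow moves {\em upward} in $s$, along geodesics. The product with $\br$ of a line in a horizontal or vertical leaf is an isometrically embedded hyperbolic plane. Two flow lines have the same upper (resp. lower) endpoint only if they lie over the same vertical (resp. horizontal) leaf. A point is {\em above} a set if it is reached from that set by flowing upward.

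Let $E$ denote $V_{\chi_0}$ or $\fh_{\chi_0^2}$. We choose $\chi_0\in U$ with a large factor $t^u$, so that $\varphi_{-s}^*$ contracts $E$-valued forms at a very large exponential rate. If $\iota$ denotes contraction with the generator of the flow, then
$$P\alpha=\int_0^\infty\varphi_{-s}^*\iota\alpha\,ds$$
satisfies $dP+Pd=1$. This holds on every cover of $M$, and after any unitary twist. We apply $P$ to forms which, together with their differentials, are continuous and bounded. It preserves the {\em rapidly decreasing} forms, those which are $O(e^{-3r})$ at hyperbolic distance $r$ from a base point. The form $P\alpha$ is supported above the support of $\alpha$.

For $E^*$ there is a similar operator $P^*$, which flows downward. Every statement below has a dual version, with up and down, and vertical and horizontal, exchanged.

\subsection{Fluxes}

Fix $\gamma\in\Gamma$ which moves upward and fixes a regular point $p\in\cO$ and the four half-leaves at $p$. Let $\ell$ and $\ell^*$ be the vertical and horizontal leaves through $p$, and let $\gamma^\pm$ be the upper and lower endpoints of $p\times\br$.

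Let $H\subset\Gamma$ be quasi-convex of infinite index, with limit set $\partial H$. Let $\alpha$ be a closed compactly supported 2-form on $X=H\backslash H^3$, with values in a unitary twist of $E$. We use the same letter for its lift. Choose a closed $H$-cocompact neighbourhood $N$ of the convex hull which contains the support of $\alpha$. Take it so large that every flow ray converging to $\partial H$ enters it. Then the set of points above $N$ is closed. Furthermore:
\begin{itemize}
\item[$(*)$] If $q$ is above $N$ and far from $N$, the part of $N$ over the vertical leaf of $q$ is lower than $q$. Its projection to the level of $q$ lies within distance $1$ of $q$.
\end{itemize}
Indeed, place $q$ at $i$ in the upper half-plane, with a point of $N$ directly below it. A geodesic from this point to a point of modulus at least $1$ passes near $q$, and $N$ is quasi-convex.

Let $g\in\Gamma$ be such that the {\em exit point} $g^{-1}\gamma^+$ is not in $\partial H$. By $(*)$, the {\em flux}
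$$\phi_g(\alpha)=\int_{\ell\times\{s\}}P(g\alpha)\in E$$
is defined for large $s$ and does not depend on $s$. Dual fluxes are denoted by $\phi^*_g$. Their exit points are $g^{-1}\gamma^-$.

\begin{lemma}\label{detect}
If $[\alpha]\neq0$ in $H^2_c(X,E)$, then $\phi_g(\alpha)\neq0$ for some $g$. The exit point can be chosen outside any given finite union of $H$-orbits.
\end{lemma}

\begin{pf}
Suppose not. The translates of $\ell$ are dense, and $H$ acts properly off $\partial H$. So, among the vertical leaves whose endpoint is not in $\partial H$, a dense set of regular ones carry zero flux.

Work far from $N$, where $P\alpha$ is closed. By $(*)$, its support meets a vertical leaf of a level in a set of diameter at most $2$. For $q$ within distance $2$ of this set along the leaf, let $f(q)$ be the integral of $P\alpha$ up to $q$, starting from a point of the leaf at distance $5$ from $q$. Put $f=0$ elsewhere.

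To see that $f$ is well defined, let $F$ be a local primitive of $P\alpha$. The starting points lie outside the support, where $F$ is locally constant. The two ends of a regular leaf give the same value of $F$, by density and the vanishing of the flux. Near a singular leaf, adjacent sectors share a prong. So all choices give the same value, and $f-F$ is locally constant. The same vanishing shows that $f(q)=0$ at distance more than $1$ from the support. Thus $df=P\alpha$ far from $N$. If $\beta$ is a cutoff function vanishing near $N$, then $P\alpha-d(\beta f)$ is a compactly supported primitive of $\alpha$ on $X$.
\end{pf}

\begin{lemma}\label{span}
Let $J$ be a nonsingular vertical segment. The elements $c\in\Gamma$ such that $c\ell^*$ crosses $J$ span the image of $\bc\Gamma$ in $End(E)$. This image is $End(V\otimes\bc)$ or $End(\fh^+)\oplus End(\fh^-)$.
\end{lemma}

\begin{pf}
Call their span $\mathcal A_J$, so that $\mathcal A_{gJ}=g\mathcal A_J$. Thicken $J$ to a rectangle. A high power of $\gamma^{-1}$ makes the rectangle long and thin. The horizontal foliation of the fibre is minimal, so all horizontal leaves of this rectangle then cross a translate of any given vertical segment $J'$. Hence $\dim\mathcal A_J\leq\dim\mathcal A_{J'}$, and all these dimensions agree. So $\mathcal A_J$ does not change when $J$ is shrunk or slid horizontally. By connectedness, it is independent of $J$. It is therefore a left ideal, and it contains invertible elements. The last assertion is Burnside's theorem.
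\end{pf}

\subsection{Linking}\label{linking}

Fix a small rectangle $Q\subset\cO\times\{0\}$ centred at $p$, and put $J=Q\cap\ell$. Let $(H,N,\alpha)$ be as above, and let $(H',N',\alpha')$ be similar data for $E^*$. Suppose that $c\ell^*$ crosses the interior of $J$. As $n\to\infty$, the sets $c\gamma^{-n}gN$ and $\gamma^ng'N'$ converge to $c\gamma^-$ and $\gamma^+$. So for large $n$, every flow line meeting both sets passes through the interior of $Q$. Flow lines through $Q$ meet the first set only far below $Q$, and the second only far above it.

On $Q$, the closed form $P(c\gamma^{-n}g\alpha)$ is supported in a thin horizontal strip around $c\ell^*$, and its integral across this strip is $\pm c\gamma^{-n}\phi_g(\alpha)$. Likewise $P^*(\gamma^ng'\alpha')$ is supported in a thin vertical strip around $\ell$. Stokes' formula reduces the following integral to an integral over $Q$:
\begin{equation}\label{lk}
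\int_{H^3}\la P(c\gamma^{-n}g\alpha),\gamma^ng'\alpha'\ra
=\pm\la c\gamma^{-n}\phi_g(\alpha),\gamma^n\phi^*_{g'}(\alpha')\ra .
\end{equation}

\section{Chambers}\label{chamber}

\subsection{Cutting and regluing}

Let $S_1$ and $S_2$ be two more copies of one component of $R$, and put $S=S_0\sqcup S_1\sqcup S_2$. A {\em chamber} is a cover $X\to M$, possibly disconnected, together with an embedding $S\to X$ lifting the map $S\to M$, and finitely many classes in $H^1(X,S;\bz)$. These classes define flat line bundles $y\in(\bc^*)^r$, trivialized along $S$.

We use closed chambers and {\em open} ones. In an open chamber, the group of each component is quasi-convex. It is the free product of a free group and of the groups of the components of $S$ that it contains. Open chambers exist, by Klein's combination theorem.

Cut $X$ along $S_0$ and insert $W$. The result is a cover $X^\sharp$ of $M$, obtained by a cut and cross-join operation, compare \cite{CLR}. It carries a flat line bundle $\mathcal L$, which is $\chi z^v$ on $W$ and $\chi y$ on $X$, with additional transition factors $x_1$, $x_2$ across $S_1$, $S_2$. We study the coefficient systems $V\otimes\mathcal L$ and $\fh\otimes\mathcal L^2$.

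In this section $\chi=\chi_0$, $z=1$ and $y$ is unitary. Cohomology is computed with rapidly decreasing forms. Thanks to $P$, both $X$ and $\hat M$ are acyclic.

Let $K=H^1(S,E)$. For $a\in K$, form the {\em source} $\alpha_a=d\beta\wedge a$, where $\beta$ goes from $0$ to $1$ across a collar of $S$. After a correction in the collar, $P\alpha_a$ is a closed form on $X$ cut along $S$, with jump $a$. By Mayer--Vietoris, this identifies $K$ with $H^1$ of the cut manifold. The boundary values are $(La,La+a)$ for some $L\in End(K)$, and
\begin{equation}\label{L}
\la La,b\ra=\pm\int_X\la P\alpha_a,\alpha_b\ra+(\text{a term independent of }X).
\end{equation}
Write $L^V$ and $L^\fh=L^+\oplus L^-$ for the two choices of $E$. In an open chamber $a\mapsto[\alpha_a]\in H^2_c(X,E)=H_1(X,E)$ is injective, since the surface groups are independent free factors.

The group $H^1(X^\sharp,E)$ is the intersection of two subspaces of $K\oplus K$, each of half the dimension. One is $\{(La,La+a)\}$. The other is the sum of the boundary values from $W$ and of the graphs of $x_1$, $x_2$ (of $x_1^2$, $x_2^2$ in the case of $\fh$). So it is nonzero exactly when a determinant $\Delta^E(x_1,x_2)$ vanishes. Its classes are represented by forms which equal $P\alpha_a$ outside $W$ and the collars. On these compact pieces, the forms depend linearly and continuously on $a$ and on the restriction of $P\alpha_a$ to the collars.

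A {\em resonance} is a point of $(\bc^*)^2$ where $\Delta^V$ and $\Delta^\fh$ vanish with independent differentials. There, let $\psi_\pm$ and $\xi_\pm$ generate $H^1$ with coefficients in $V\otimes\mathcal L^{\pm1}$ and in $\fh\otimes\mathcal L^{\pm2}$. Put
$$I_\pm=\int_{X^\sharp}\la[\psi_\pm,\psi_\pm],\xi_\mp\ra .$$
By the decay of $P$ and dominated convergence, $L$, the resonances and $I_\pm$ vary continuously under geometric convergence of chambers.

\subsection{Links}

Let $H_i$ be the groups of the components of an open chamber, with sets $N_i$ as in section \ref{flow}. A {\em link} consists of two or three {\em ends}. These are translates $c\gamma^{-n}gN_i$ (lower ends) or $c\gamma^ngN_i$ (upper ends), each joined to $(p,0)$ by a geodesic {\em leg}. We require the limit points $c\gamma^\mp$ of the ends to be distinct.

Take finitely many links, whose exit points lie off the limit sets and in distinct $H_i$-orbits. Attach copies of them equivariantly to the $N_i$, and repeat, to get trees of spaces. These consist of convex sets and long legs with bounded overlaps. For large $n$, they are quasi-isometrically embedded, with constants independent of $n$, by the usual combination argument, \cite{Gi}. They define a new open chamber, which converges geometrically to the old one as $n\to\infty$.

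Give each leg $e$ a parameter $y_e$, the transition factor of $y$ when $e$ is crossed upward. Flow lines are uniform quasi-geodesics, and the height changes by a large amount along each leg. Hence:
\begin{itemize}
\item[$(**)$] An upward flow segment between two vertices of the tree crosses all intermediate legs upward.
\end{itemize}
Expand \eqref{L} as a sum over translates of the sources. Expand likewise the integrals of $\la[P\alpha_a,P\alpha_{a'}],P^*\alpha_b\ra$, their duals, and the restrictions to collars. Every nonzero term involves upward flow segments between the translates. So by $(**)$, only nonnegative powers of the $y_e$ occur. All these quantities thus extend holomorphically to the polydisc $|y_e|\leq1$, and putting all the parameters of a link equal to $0$ deletes it. By the maximum principle, the extensions converge uniformly as $n\to\infty$. In particular, for large $n$ a resonance of the old chamber continues holomorphically over the polydisc, and so do $I_\pm$.

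\begin{lemma}\label{generic}
One can attach arbitrarily long links to an open chamber so that the values of $(L^V,L^+,L^-)$ at unitary parameters are Zariski dense.
\end{lemma}

\begin{pf}
Use links with one lower end $c\gamma^{-n}gN_i$, one upper end $\gamma^ng'N_j$, and one parameter $y_e$. The coefficient of $y_e$ in $L^V$, and that of $y_e^2$ in $L^\fh$, are given by \eqref{lk}.

By Lemmas \ref{detect} and \ref{span}, the forms $\la c\phi_g(\alpha_a),\phi^*_{g'}(\alpha_b)\ra$ span all bilinear forms in $(a,b)$, or all those preserving $\fh^\pm$. This remains true if finitely many orbits of exit points are excluded. So we can choose two families of links, with inequivalent exit points, which give bases for $V$ and for $\fh$ respectively. The powers of $\gamma$ form a Zariski dense subset of their closure in any tail. Hence the forms \eqref{lk} are still bases for infinitely many $n$.

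Give the first family the parameters $0$, and the second one small generic parameters. At this point the first family does not affect $L^\fh$ to first order. So the differential of $(L^V,L^\fh)$ is block triangular and onto. No nonzero polynomial can then vanish at all unitary parameters.
\end{pf}

\subsection{Links with three ends}

\begin{lemma}\label{tripod}
Let $X_1\sqcup X_2$ be an open chamber with $S_0\cup S_1\subset X_1$ and $S_2\subset X_2$. Assume that it has a resonance where $\psi_\pm$ live on $X_1^\sharp$ and $\xi_\pm$ live on $X_2$. There is a finite list of links such that, for every large $n$, one of them makes $I_+$ a nonzero function of its parameters. Their exit points can avoid any finite set of orbits. The same holds for $I_-$.
\end{lemma}

\begin{pf}
Let $\alpha$ and $\alpha'$ be the sources of $\psi_+$ and $\xi=\xi_-$. By Lemma \ref{detect}, choose $g_0$, $g_1$ with nonzero fluxes of $\alpha$ and inequivalent exit points. Choose $g_2$ with $\phi_{g_2}^*(\alpha')\neq0$. Take three disjoint consecutive subsegments of $J$, and corresponding finite spanning sets $\cC_-$, $\cC_0$, $\cC_+$ as in Lemma \ref{span}. Put $g_c=c\gamma^{-n}g_0$ for $c\in\cC_0$, and $g_c=c\gamma^{-n}g_1$ for $c\in\cC_\pm$. Our links have the upper end $N'=\gamma^ng_2N_2$ and the lower ends $g_cN_1$, $g_{c'}N_1$, where $c\in\cC_0$ and $c'\in\cC_\pm$.

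Let $\omega_c=P(g_c\alpha)$, and let $f_c$ be its integral across $Q$. For each of the three sets, the $f_c$ span $V\otimes\bc$. Identify $X_2$ with the quotient by the stabilizer $H'$ of $N'$, and denote the push-forward to $X_2$ by $\Sigma$. Let $f'\neq0$ be the integral of $\xi$ across $Q$.

On $X_2$, the system $V\otimes\mathcal L$ is acyclic. Our Mayer--Vietoris argument applies equally to bounded forms, and to those supported above a given $H'$-cocompact set containing $N'$. So there is a bounded form $\psi_c$, with values in $V\otimes\mathcal L$, which satisfies $d\psi_c=\Sigma(g_c\alpha)$ and equals $\Sigma\omega_c$ except above $N'$.

Attach one of the links, with parameters $y_1$, $y_2$ on the lower legs. Then $L$ is block triangular with unchanged diagonal blocks, so the resonance does not move. By $(**)$, forms issued from two different lower ends can overlap with $\xi$ only below an upper end that they share. Hence the coefficient of $y_1y_2$ in $I_+$ is $2I(c,c')$, where
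$$I(c,c')=\int_{X_2}\la[\psi_c,\psi_{c'}],\xi\ra .$$

Since $[V,V]=\fh$, there are $c\in\cC_0$ and a vector $e$ with $\la[f_c,e],f'\ra\neq0$. Choose scalars $\nu_{c'}$ such that $\sum\nu_{c'}f_{c'}$ equals $e$ over $\cC_-$ and $-e$ over $\cC_+$. Put $\omega=\sum\nu_{c'}\omega_{c'}$. On $Q$ we have $\omega=dF_0$, where $F_0$ vanishes near the horizontal sides and equals $e$ on the middle strip.

Let $\kappa$ be a function on $Q$ which vanishes near the vertical sides and equals $1$ near the flow lines meeting $N'$. Extend $F_0$ and $\kappa$ along the flow. Let $\beta(s)$ go from $0$ to $1$ on $[-1,0]$, and put $F=\beta\kappa F_0$. By section \ref{linking}, $\omega-dF$ vanishes above level $0$ on every flow line meeting $N'$. In particular it vanishes on $N'$, so $\Sigma(\omega-dF)$ is a form with values in $V\otimes\mathcal L$. Therefore
$$\sum\nu_{c'}\psi_{c'}=\Sigma(\omega-dF)+dF',$$
where $F'$ is bounded and supported above $N'\cup H'(Q\times[-1,0])$.

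By $(**)$, $F'$ vanishes on the support of $d\psi_c$. So $dF'$ contributes nothing to $\sum\nu_{c'}I(c,c')$, by Stokes' formula. The other term unfolds to
$$\int_{H^3}\la[\psi_c,\omega-dF],\xi\ra .$$
The integrand is supported below level $0$, on flow lines which pass through $Q$ and meet $N'$. There $\psi_c=\omega_c$, again by $(**)$. On the support of $\omega_c$ in this region, $\omega-dF=-e\,d\beta$. So the integral equals $\pm\la[f_c,e],f'\ra\neq0$, and some $I(c,c')$ is nonzero. For $I_-$, turn everything upside down.
\end{pf}

\begin{Prop}\label{closed}
There is a closed connected chamber, with a unitary $y$, which has a resonance with $I_+I_-\neq0$. One can require $L^V$ to lie in any given nonempty Zariski open set.
\end{Prop}

\begin{pf}
Take open chambers $X_1\supset S_0\cup S_1$ and $X_2\supset S_2$, each made generic by Lemma \ref{generic}. Choose for $x_1$ a simple root of the determinant for $V$ on $X_1^\sharp$, and for $x_2$ a simple root of the determinant for $\fh^+$ on $X_2$. By genericity, the other determinants do not vanish at these values. So Lemma \ref{tripod} applies.

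Attach a long link for $I_+$ and one for $I_-$. Each of $I_\pm$ is nonzero on a coordinate face of the polydisc. Their product is therefore nonzero at some unitary point. Next apply Lemma \ref{generic} to make $L^V$ generic, with links so long that this resonance survives.

The resulting group $H$ is a retract of a finite index subgroup of $\Gamma$. It is the intersection of a decreasing sequence of finite index subgroups of the latter. The corresponding closed covers converge geometrically to our chamber, and the retraction extends $y$ to them. A sufficiently deep one has the required properties.
\end{pf}

\section{A hypersurface of nondegenerate characters}\label{sheet}

We now let $\chi$ and $z$ vary as well. For a closed chamber, $L=L^V$ is defined whenever $X$ is acyclic, and it is algebraic in $(\chi,y)$. Let $k=\dim H^1(S_1,V_\chi)$. For fixed $\chi\in U$, the subspace
$$\Lambda(\chi,z)\oplus\mathrm{graph}(x_1)\oplus\mathrm{graph}(x_2)$$
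defines a morphism from $(\mathbb P^1)^3$ to a Grassmannian. It is nonconstant in each variable, by Proposition \ref{chain}. The determinant $\Delta=\Delta^V(z,x_1,x_2)$ is the pull-back of a Schubert divisor, which is indexed by $L$. The following conditions hold for generic $L$.
\begin{itemize}
\item[(G1)] The surface $\{\Delta=0\}\subset(\mathbb P^1)^3$ is smooth and irreducible, and the intersection of the two subspaces has dimension one along it.
\item[(G2)] For generic $z$, $\Delta$ has bidegree $(k,k)$ in $(x_1,x_2)$, and all its coefficients are nonzero. Its roots $r_i$ at $x_2=0$ and $s_i$ at $x_2=\infty$ satisfy $r_ir_j\neq s_{i'}s_{j'}$ for all indices, and $r_i/r_j\neq s_{i'}/s_{j'}$ whenever $i\neq j$.
\end{itemize}
Indeed, (G1) follows from Kleiman's transversality theorem, \cite{Kl}: the singular locus of the Schubert divisor has codimension $4$, and a smooth ample divisor is connected. For (G2), decouple $S_0$. The determinant becomes $\det(1-\mathrm{diag}(x_1-1,x_2-1)L)$. Diagonal matrices give nonzero coefficients. If $L_{21}=L_{22}=1$, the Schur complements at $x_2=0$ and $\infty$ are $L_{11}-\frac12L_{12}$ and $L_{11}-L_{12}$, and these are arbitrary.

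Fix a chamber as in Proposition \ref{closed} satisfying (G1) and (G2). These conditions then hold for Zariski generic $(\chi,y)$. The components of $S$ are homologically independent in $X$, so $X^\sharp$ is connected. Let $\bt$ be the torus with coordinates $(\chi,y,z,x_1,x_2)$, and write $\bt=\bt'\times\bc^*$, where the last coordinate is $x_1$. The line bundle $\mathcal L$ defines a homomorphism $\bt\to T(X^\sharp)$. By (G1), the preimage of $Z(X^\sharp)$ has a unique component $\cF$ which dominates $\bt'$. It is a hypersurface, defined over a number field, and $\cF^{-1}=\cF$.

\begin{Prop}\label{good}
Over a nonempty Zariski open subset of $\bt'$, the preimage of $Z(X^\sharp)$ equals $\cF$. Each fibre there consists of $k$ points, which are nondegenerate and transverse to $[S_1]$. Moreover, the projection of $\cF\cap\bt^1$ has nonempty interior in $(\bt')^1$.
\end{Prop}

\begin{pf}
Generically $\Delta$ has $k$ simple roots in $x_1$. If $[S_1]\cup\psi_+$ vanished, the class $\psi_+$ would extend to first order in $x_1$, and the root would be multiple. This gives transversality.

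Consider the curve $\Delta^V=0$ through the resonance of Proposition \ref{closed}. Along it, $\psi_\pm$ can be chosen holomorphic, and so the second term of \eqref{twist} is holomorphic. The system $\fh\otimes\mathcal L^2$ is acyclic near the resonance, except at the resonance itself. There $[\psi_+,\psi_+]$ is not exact, because $I_+\neq0$. So its primitive has a pole, whose leading coefficient can be taken to be a nonzero multiple of $\xi_+$. Since $I_-\neq0$, the first term of \eqref{twist} has a pole too. Thus $\tau\neq0$ on a nonempty open subset of $\cF$. As $\cF$ is irreducible and the condition is constructible, $\tau\neq0$ on a Zariski open subset.

Now take unitary parameters. Attaching $S_0\times[0,1]^2$ gives a cobordism $Y$ from $\hat M\sqcup X$ to $X^\sharp$, over which $V\otimes\mathcal L$ extends. The twisted signature of $Y$ is at most $\dim H_2(Y,\hat M\sqcup X;V\otimes\mathcal L)=k_0$ in absolute value. By the signature theorem of \cite{APS}, applied with the involution $\star$, this signature equals $\pm(\eta(X^\sharp)-\eta(\hat M)-\eta(X))$ plus a local integral. That integral does not depend on $\mathcal L$, and $\eta(X)$ does not depend on $z$.

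By Proposition \ref{chain}(1), $\eta(X^\sharp)$ therefore differs at $z=1$ and at $z=z_0$, for an open set of the other parameters. So the circle $|z|=1$ meets the preimage of $Z(X^\sharp)$. Hence $\cF\cap\bt^1$ has real codimension one in $\bt^1$. Proper subvarieties of $\cF$ meet $\bt^1$ in smaller dimension, and the last assertion follows.
\end{pf}

\section{Proof of Theorem \ref{main}}\label{end}

It remains to check the second hypothesis of Proposition \ref{criterion}. We use M. Laurent's theorem, \cite{La}: the Zariski closure of a set of torsion points of a torus is a finite union of torsion cosets. Let $\cF$ be defined over a number field $\mathsf k\ni\sqrt{-1}$, and put $D=k[\mathsf k:\bq]$. Let $\varsigma\in\bt'$ be the point with $x_2=-1$ and all other coordinates equal to $1$.

\begin{lemma}\label{torsion}
The following hold for all torsion points $\pi$ outside a proper subvariety of $\bt'$. Let $\theta=(\pi,x)\in\cF$.
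\begin{enumerate}
\item Let $\theta'=(\pi',x')\in\cF$, with $\pi'\in\{\pi,\pi\varsigma\}$. Then $xx'$ is not a root of unity, and neither is $x/x'$ unless $\theta'=\theta$.
\item If $0<|a|<b\leq D$, then $\theta^a$ is not the $b$-th power of a point of $\cF$.
\item If $\zeta\neq1$ has order at most $D$ and lies in the $(x_1,x_2)$-subtorus, then $\zeta\theta\notin\cF$.
\end{enumerate}
\end{lemma}

\begin{pf}
By (G2), $\cF$ has trivial stabilizer in the $(x_1,x_2)$-subtorus. This gives (3).

If (1) fails for a dense set of $\pi$, then on some component of the variety of pairs $(\theta,\theta')$, a nonzero power of $xx'^{\pm1}$ is a monomial in $\pi$, by Laurent's theorem. Restrict to a generic line in the $x_2$ direction. The roots have finite nonzero limits at $x_2=0$ and $\infty$, so $xx'^{\pm1}$ is constant. By (G2), the only possibility is $x=x'$. If $\pi'=\pi\varsigma$, this forces $\varsigma\cF=\cF$, which is excluded.

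If (2) fails densely, then the images of $\cF$ under the $a$-th and $b$-th power maps coincide. The amoeba $\log|\cF|$ is then invariant under the dilation by $b^2/a^2$. It lies at bounded distance from a finite union of rational hyperplanes through the origin, so it is contained in this union. Some nontrivial monomial then has modulus one on an open subset of $\cF$, and so is constant on $\cF$. This contradicts (G2).
\end{pf}

Enlarge this subvariety so that Proposition \ref{good} applies outside it. By Laurent's theorem, its torsion points lie in finitely many proper algebraic subgroups. Choose $\pi$ of order $m=2^s\geq8$, outside these subgroups, and in the projection of $\cF\cap\bt^1$. We can arrange that the order of the $x_2$ coordinate of $\pi$ exceeds $2D$ times the order of every other coordinate. Then $\pi^{m/2}=\varsigma$, and all powers of $\pi$ of order at most $D$ lie on the $x_2$ axis. Every odd power of $\pi$ generates $\la\pi\ra$, so it also avoids the subvariety.

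Let $A=\la\pi\ra\times S^1$, and let $\cR$ be the set of points of $\cF\cap A$ lying over odd powers of $\pi$. It is finite and nonempty. By Proposition \ref{good}, the first hypothesis of Proposition \ref{criterion} holds on $X^\sharp$. By Lemma \ref{torsion}(1), the points of $\cR$ have infinite order. Call two of them {\em commensurable} if their $x_1$ coordinates span the same line in $\bar\bq^*\otimes\bq$.

We claim that a commensurability class has at most $D$ elements. The group $Gal(\bar\bq/\mathsf k)$ has at most $D$ orbits on the points of $\cF$ over odd powers of $\pi$. Suppose that $\theta$ and $\sigma\theta\neq\theta$ are commensurable. Then $\sigma$ and its powers act on their line by $\pm1$. If $\sigma$ fixes $\pi$, this contradicts Lemma \ref{torsion}(1). Otherwise, since $\sigma$ fixes $\sqrt{-1}$, some power of it acts on the $m$-th roots of unity by the exponent $1+m/2$. This power multiplies every odd power of $\pi$ by $\varsigma$, which contradicts the same statement.

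Choose a class, and in it a point $\chi_*$ of largest absolute value on the corresponding line. Let $\theta\in\cR\setminus\{\chi_*^{\pm1}\}$, and let $b$ be its order in $A/\la\chi_*\ra$. If $\theta$ is not in the class, then $b=\infty$. If it is, then $\theta^b=\chi_*^a$ with $0<|a|\leq b$. Suppose that $b\leq D$. Lemma \ref{torsion}(2) gives $|a|=b$, so $\theta=\zeta\chi_*^{\pm1}$ with $\zeta^b=1$. By the choice of $\pi$, the element $\zeta$ lies in the $(x_1,x_2)$-subtorus. Lemma \ref{torsion}(3) then gives $\zeta=1$, a contradiction. Hence $b>D$.

A Haar-random character of the discrete group $A/\la\chi_*\ra$ is trivial on $\theta$ with probability $1/b$. These probabilities have sum less than $1$. So some character $\epsilon_0$ satisfies $\cR\cap\ker\epsilon_0=\{\chi_*^{\pm1}\}$. Proposition \ref{criterion} now applies to the finite cover $X^\sharp$ of $M$, and Theorem \ref{main} is proved.

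\end{document}
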